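\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\hG}{\widehat{\mathbf{G}}}
\newcommand{\hS}{\widehat{S}}
\newcommand{\hV}{\widehat{\mathbb{V}}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\hg}{\widehat{\mathfrak{g}}}
\newcommand{\fm}{\mathfrak{m}}
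\newcommand{\fs}{\mathfrak{s}}
\newcommand{\hs}{\widehat{\mathfrak{s}}}
\newcommand{\adeg}{\operatorname{\widehat{deg}}}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The Zilber--Pink conjecture for non-arithmetic ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma\subset\PU(1,n)$, $n>1$, be a non-arithmetic lattice. We prove the Zilber--Pink conjecture, isolated points included, for the integral variation of Hodge structure carried by the ball quotient $S_\Gamma$, provided that the Galois conjugates of $\Gamma$ lie in groups of real rank at most one. This condition is empty for $n=2$, and every non-arithmetic lattice in the literature satisfies it. Without it, we prove the conjecture for the Hodge generic curves and surfaces of $S_\Gamma$ defined over $\Qbar$. The proof rests on height bounds for atypical points, which come from the positivity of the Hodge bundle and from the Schwarz lemma.
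\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $\Gamma\subset\PU(1,n)$ be a torsion free lattice, with $n>1$, and let $S_\Gamma=\Gamma\backslash\B^n$. The adjoint trace field $K$ of $\Gamma$ is totally real, and $\Gamma$ is virtually contained in the integral points of a $K$-form $\bG$ of $\SU(1,n)$. Baldi and Ullmo \cite{BU} attach to $S_\Gamma$ a polarised integral variation of Hodge structure ($\Z$-VHS) $\hV$, with monodromy group $\hG=\Res_{K/\Q}\bG$. Its period map is dominant exactly when $\Gamma$ is arithmetic. In the other case, they show that totally geodesic subvarieties are atypical intersections in the period domain, and that the maximal ones are finite in number. This finiteness was obtained independently by Bader, Fisher, Miller and Stover \cite{BFMS}, and was made quantitative by Hu and Zhang \cite{HZ}.

As \cite[Remark 6.1.5]{BU} explains, that theorem is one consequence of Klingler's Zilber--Pink conjecture \cite{Kl} for the pair $(S_\Gamma,\hV)$. For an irreducible subvariety $Y\subset S_\Gamma$, let $D_Y$ be the Mumford--Tate domain of $\hV|_Y$, and define the \emph{defect}
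\[
\delta(Y)=\dim D_Y-\dim Y .
\]
A subvariety $Y$ of $W$ is \emph{atypical in $W$} if $\delta(Y)<\delta(W)$. Points are allowed. We use the following form of the conjecture, for which see \cite{DR} and \cite[Conjecture 2.5]{BKU}.\footnote{In \cite{BKU}, special subvarieties mapping into the singular locus of the period image are also declared atypical. We keep to the numerical definition, which is the usual one for Shimura varieties.}

\begin{conj}[Zilber--Pink]\label{zp}
An irreducible subvariety $W\subset S_\Gamma$ contains only finitely many maximal atypical subvarieties.
\end{conj}

Functional transcendence controls the atypical subvarieties of positive dimension \cite{DR,BKU}, but it says nothing about isolated atypical points. Those require arithmetic input, which is available in few situations. For Shimura varieties, the known cases include the Andr\'e--Oort conjecture \cite{Ts,PST}, asymmetric curves in $Y(1)^n$ \cite{HP12}, certain curves meeting the boundary, and subvarieties that are far from being defined over $\Qbar$. We refer to \cite{Da} for a survey. The case of curves in $\mathcal{A}_2$ has recently been announced \cite{OA1,OA2}. For $S_\Gamma$, the distribution of special points is the subject of the conjectures which close \cite{BU}. The purpose of this paper is to prove Conjecture \ref{zp} for $S_\Gamma$, points included, under a hypothesis on signatures.

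\subsection{Main results}
For $\sigma:K\to\R$ write $G_\sigma=\bG\times_{K,\sigma}\R$, and let $r$ be the number of non-compact $G_\sigma$. The lattice is non-arithmetic if and only if $r\geq2$. We fix a model of $S_\Gamma$ over $\Qbar$ \cite[Section 7.4]{BU}.

\begin{thm}\label{main}
Let $\Gamma\subset\PU(1,n)$ be a non-arithmetic lattice. Let $W\subset S_\Gamma$ be an irreducible subvariety defined over $\Qbar$ whose generic adjoint Mumford--Tate group is $\Q$-simple, for example $S_\Gamma$ itself or a Hodge generic subvariety. Assume that one of the following holds:
\begin{itemize}
\item[(a)] every $G_\sigma$ has real rank at most one;
\item[(b)] $\dim W\leq2$.
\end{itemize}
Then $W$ contains only finitely many maximal atypical subvarieties.
\end{thm}

Condition (a) is automatic when $n=2$. The literature contains two commensurability classes of non-arithmetic lattices with $n>2$, and both satisfy it (Section \ref{examples}). In dimension two the hypothesis on the Mumford--Tate group is automatic as well.

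\begin{cor}\label{cor1}
For every non-arithmetic lattice $\Gamma\subset\PU(1,2)$, Conjecture \ref{zp} holds for $S_\Gamma$ and for all its subvarieties defined over $\Qbar$.
\end{cor}

When $r$ is large there are no typical intersections, and the theorem describes the whole Hodge locus.

\begin{cor}\label{cor2}
Assume \textup{(a)} and $r>n$. Then the Hodge locus of $(S_\Gamma,\hV)$ is a finite union of strict algebraic subvarieties. In particular the $\Z$-special points are not Zariski dense in $S_\Gamma$, as predicted by \cite[Conjecture 7.2.4]{BU}.
\end{cor}

For example, consider the curves
\begin{equation}\label{curves}
y^{20}=x^6(x-1)^6(x-s)^9(x-t)^9,
\end{equation}
and the twelve dimensional part of their Jacobians on which $\mu_{20}$ acts by primitive characters. The pairs $(s,t)$ at which this abelian variety acquires an exceptional endomorphism, or any exceptional Hodge tensor, form a finite union of curves and points.

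We do not prove Conjecture \ref{zp} in full. For $W=S_\Gamma$, the first case left open would be a lattice in $\PU(1,3)$ with a conjugate of signature $(2,2)$. Subvarieties that are not defined over $\Qbar$, or whose adjoint group is not simple, are not treated.

\subsection{Strategy}
We first show that the target of the period map is a Shimura variety. For $n=2$ this follows from the work of Langer and Simpson \cite{LS}. In general we use the Ax--Schanuel theorem, in the way it is used in \cite{ACZ,Gao} to compute the rank of Betti maps.

\begin{prop}\label{modular}
After replacing $\Gamma$ by a finite index subgroup, the period map of $\hV$ is a quasi-finite morphism $\psi:S_\Gamma\to\hS$, defined over $\Qbar$, to a connected Shimura variety with group $\hG$.
\end{prop}

The domain $D$ uniformising $\hS$ has $\B^n$ as a factor. By the Schwarz lemma, the projection $D\to\B^n$ preserves the Kobayashi norm of the vectors tangent to $S_\Gamma$. We call this property \emph{domination} (Definition \ref{dominated}). From that point on it is all we need to know about $\Gamma$.

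\begin{thm}\label{general}
Let $\hS$ be a Shimura variety with a ball factor, as in Section \ref{notations}. Let $\psi:W\to\hS$ be a dominated quasi-finite morphism over $\Qbar$, with $W$ irreducible and $\psi(W)$ Hodge generic. If \textup{(a)} or \textup{(b)} holds, then $W$ contains only finitely many maximal atypical subvarieties.
\end{thm}

We follow the Pila--Zannier strategy in the form of \cite{HP16,DR}, and the main task is to bound the height of an atypical point. We build an abelian scheme on $\hS$ whose endomorphisms witness every atypical point, and we show that such a point is of one of two kinds.

For a point of the first kind, the Mumford--Tate group stabilises a large subspace of $H^{1,0}$. The determinant of this subspace comes from a motive with complex multiplication, so the averaged Colmez formula bounds its arithmetic degree. (Partial heights of CM motives play a similar role in \cite{PST}.) On the other hand, by Ax--Schanuel, this degree is the height attached to a big line bundle. That step is modelled on the use of the Betti form in \cite{DGH}.

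For a point of the second kind, an endomorphism maps the tautological line of $\B^n$ to that of another factor of $D$. The two lines then have almost the same arithmetic degree, while domination makes the difference of the two line bundles big. This is the mechanism found by Habegger and Pila for asymmetric curves \cite{HP12}, see also \cite{Orr}. Here the asymmetry is not an assumption: it holds automatically, and in every dimension.

\subsection{Sketch of the proof of Theorem \ref{main} (in the simplest case)}
Let $n=2$, $W=S_\Gamma$ and $[K:\Q]=r=3$. Then $S_\Gamma$ is a surface in a quotient of $\B^2\times\B^2\times\B^2$, uniformised by $x\mapsto(x,f_2(x),f_3(x))$. Let $V_1,V_2,V_3$ be the standard representations of the three factors. Let $s$ be a point of the Hodge locus, of degree $d$ and height $h$, and let $M$ be its Mumford--Tate group.

If the $V_i$ are reducible under $M$, each contains a stable line of pure Hodge type. Prescribing these lines imposes three conditions on a point of a surface, and $s$ is of the first kind. If they are irreducible, then $s$ lies on a diagonally embedded $\B^2$. It is of the second kind, and we use that $f_2$ contracts distances.

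If such points were Zariski dense, infinitely many of them would therefore satisfy $h\ll_\epsilon(dh)^\epsilon$. By the Masser--W\"ustholz theorem, their exceptional endomorphisms would have size polynomial in $d$. Counting Galois conjugates then contradicts Ax--Schanuel.

\subsection{Outline of paper}
Section \ref{recollections} collects the results we quote. In Section \ref{secmodular} we prove Proposition \ref{modular} and construct the abelian scheme. Section \ref{secmt} separates atypical points into the two kinds, and Section \ref{secheights} bounds their heights. The theorems and corollaries are proved in Section \ref{secfinite}. From \cite{BU} we use only the construction of $\hV$, its monodromy group, and the model over $\Qbar$. We use neither the comparison between $\Z$-special and totally geodesic subvarieties nor the corollary discussed in the erratum.

\section{Notation, terminology and recollections}\label{recollections}

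\subsection{Notations}\label{notations}
We regard $\Qbar$ as a subfield of $\C$. Subvarieties are irreducible.

Let $K$ be a totally real field, let $n\geq1$, and let $\bG$ be a simply connected $K$-form of $\SL_{n+1}$. Assume that each $G_\sigma$ is a special unitary group, and that $G_{\sigma_1}\cong\SU(1,n)$ for a distinguished place $\sigma_1$. We write:
\begin{itemize}
\item $\Sigma$ for the set of $\sigma$ with $G_\sigma$ non-compact, and $r=|\Sigma|$;
\item $\hg$ for the Lie algebra of $\hG=\Res_{K/\Q}\bG$, so that $\hg_\C=\bigoplus_\sigma\fg_\sigma$;
\item $D=\prod_{\sigma\in\Sigma}D_\sigma$ for the symmetric domain, with $D_{\sigma_1}=\B^n$, and $D^\vee$ for its compact dual;
\item $\pi:D\to\hS=\Delta\backslash D$ for the quotient by a neat congruence subgroup $\Delta\subset\bG(K)$.
\end{itemize}
We call $\hS$ a \emph{Shimura variety with a ball factor}. For $z\in D$, let $D_z$ be the smallest Mumford--Tate subdomain containing $z$. Given a quasi-finite morphism $W\to\hS$, defects and atypical subvarieties of $W$ are defined as in the introduction. If $W$ is Hodge generic, a point of $W$ above $\pi(z)$ is atypical exactly when $\codim D_z>\dim W$.

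The statements we prove descend along finite surjective morphisms $W'\to W$. We may therefore shrink $\Delta$ and $\Gamma$ at will.

\begin{defi}\label{dominated}
A morphism $W\to\hS$ is \emph{dominated} if the following holds. For every holomorphic disc in $W$, lifted to $D$, and every tangent vector $\xi=(\xi_\sigma)$ to the lift, the Kobayashi norms satisfy $\|\xi\|=\|\xi_{\sigma_1}\|$.
\end{defi}

Since $\|\xi\|=\max_\sigma\|\xi_\sigma\|$, this says that $\|\xi_\sigma\|\leq\|\xi_{\sigma_1}\|$ for all $\sigma$. For a quasi-finite morphism it forces $\dim W\leq n$.

\subsection{Ax--Schanuel}
We need two consequences of functional transcendence.

\begin{lemma}\label{as1}
Let $S$ be a smooth variety with a polarised $\Z$-VHS whose generic adjoint Mumford--Tate group is $\Q$-simple. Assume that the lifted period map $\tilde\psi:\widetilde S\to\mathcal{D}$ to the Mumford--Tate domain has discrete fibres. If $x\in\widetilde S$ is Hodge generic and $Z\subset\mathcal{D}^\vee$ is an algebraic subvariety, then
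\[
\dim_x\tilde\psi^{-1}(Z)\leq\max(0,\dim S-\codim Z).
\]
\end{lemma}

\begin{proof}
Let $U$ be a component through $x$ of larger dimension. By \cite[Theorem 1.1]{BT}, $U$ is mapped into a strict weak Mumford--Tate subdomain. This is the orbit of a point $y$ under a normal subgroup of the Mumford--Tate group of $y$. The orbit contains a Hodge generic point, so $y$ is Hodge generic. By simplicity the orbit is a point, which contradicts $\dim U>0$.
\end{proof}

\begin{lemma}\label{as2}
Let $W\subset\hS$ be a Hodge generic subvariety of dimension $w>0$, defined over $\Qbar$. There is a dense open $W^\circ\subset W$, defined over $\Qbar$, with the following properties. It meets no atypical subvariety of positive dimension. Moreover, $Z\cap\pi^{-1}(W^\circ)$ is discrete for every closed algebraic subset $Z\subset D^\vee$ of codimension at least $w$.
\end{lemma}

\begin{proof}
A subvariety $Y\subset W$ is \emph{anomalous} if it lies in a weakly special subvariety $T$ with $\dim Y>\max(0,w-\codim T)$. Atypical subvarieties of positive dimension are anomalous. By the Ax--Schanuel theorem \cite{MPT}, in the form given in \cite[Section 5]{DR}, each positive dimensional component of $Z\cap\pi^{-1}(W)$ maps into an anomalous subvariety.

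By \cite[Theorem 7.2]{DR}, the union of the anomalous subvarieties is Zariski closed. It contains no Hodge generic point, because a weakly special subvariety through such a point is either a point or $\hS$. Hence each of its finitely many components lies in a strict special subvariety. We remove these special subvarieties, which are defined over $\Qbar$.
\end{proof}

\subsection{Abelian varieties}\label{facts}
Let $(A,\lambda)$ be a polarised abelian variety of dimension $g$, defined over a number field of degree $d$. Let $h(A)$ be the maximum of $1$ and the stable Faltings height, and put
\[
N=2d\,h(A).
\]
A quantity is \emph{small} if it is bounded by $N^C$, where $C$ depends only on $g$ and $\deg\lambda$. A basis of a Euclidean lattice is \emph{small} if it and its dual basis consist of vectors of small norm.

Over a number field $F$ where $A$ is semistable, the space $\omega_A=H^0(A,\Omega^1)$ carries a lattice, given by the N\'eron model. At each complex embedding it carries the Hodge metric of $\lambda$. Subspaces and quotients $U$ inherit these structures, and $\adeg U$ denotes their Arakelov degree divided by $[F:\Q]$. If an isomorphism $U\to U'$ maps lattice into lattice and has operator norm at most $b$ at all embeddings, then
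\begin{equation}\label{slope}
\adeg U\leq\adeg U'+\dim U\cdot\log b .
\end{equation}
We use the following four results.

\begin{itemize}
\item[(A1)] The ring $\End(A)$ of geometric endomorphisms has a $\Z$-basis of small Rosati norm \cite{MW,GR2}. The Rosati norm bounds the operator norm for the Hodge metric at every embedding. By the matrix lemma \cite{GR1}, the inverse of the Hodge norm of a non-zero vector of $H^1(A(\C),\Z)$ is small. By Minkowski's second theorem this lattice has a small basis.

\item[(A2)] Every line $L\subset\omega_A$ satisfies $\adeg L\leq C_g(h(A)+\log\deg\lambda)$. This is due to Bost, see \cite[Section 4]{Gau}.

\item[(A3)] If $A$ has complex multiplication by the maximal order of a CM field $L$, then $h(A)\leq C_{g,\epsilon}|\disc L|^\epsilon$ for all $\epsilon>0$. This follows, for every CM type, from the averaged Colmez formula \cite{AGHM,YZ}, as explained in \cite[Section 3]{Ts}.

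\item[(A4)] Assume that $A$ has potentially good reduction everywhere, and let $t$ be an endomorphism of the integral Hodge structure $H^1(A(\C),\Z)^{\otimes a}$. Then the de Rham realisation of $t$ is defined over a number field $F$, and has the same Hodge norm at all embeddings of $F$. For $F$ large it preserves the lattice $H^1_{\mathrm{dR}}(A/\Oo_F)^{\otimes a}$.
\end{itemize}

The first part of (A4) holds because $t$ is absolute Hodge \cite{De82}, and its squared norm is a rational number computed by the polarisation. For the second, the \'etale and de Rham realisations of $t$ correspond under the $p$-adic comparison \cite{Bl}. The Breuil--Kisin functor is a tensor functor which recovers the de Rham lattice from the \'etale one \cite[Theorems 1.2.1 and 1.4.2]{Ki}, see \cite[Theorem 2.12]{KM} for arbitrary $p$.

\section{Modular embeddings and an abelian scheme}\label{secmodular}

\subsection{Proof of Proposition \ref{modular}}
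Pass to a finite index subgroup of $\Gamma$. By \cite[Theorem 1.3.1 and Corollary 5.2.2]{BU}, we may assume that $\Gamma$ lies in a neat congruence subgroup $\Delta\subset\bG(K)$ and is Zariski dense in $\hG$. Moreover, the standard representation $V_\sigma$ of each $G_\sigma$ underlies a polarised complex VHS on $S_\Gamma$. The compact dual of the Mumford--Tate domain $\mathcal{D}$ of $\hV$ is the product of the corresponding flag varieties. The first component of $\tilde\psi:\B^n\to\mathcal{D}$ is the identity, so Lemma \ref{as1} applies.

We claim that each $V_\sigma$ has at most two Hodge components. Let $F^p$ be the smallest non-zero step of its Hodge filtration, let $a$ be its rank, and suppose that $F^{p-1}\neq V_\sigma$. Consider the map
\[
e:\{(x,v):x\in\B^n,\ v\in F^p_x\}\longrightarrow V_\sigma,\qquad(x,v)\mapsto v .
\]
Its source has dimension $n+a$. By Griffiths transversality its differential takes values in $F^{p-1}_x$, and so has rank at most $n$. Hence every fibre of $e$ has dimension at least $a$ at each of its points.

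Now take $x$ Hodge generic and $0\neq v\in F^p_x$. The fibre over $v$ is $\tilde\psi^{-1}(Z)$, where $Z\subset\mathcal{D}^\vee$ is defined by the condition $v\in F^p$. Since $\codim Z=n+1-a$, Lemma \ref{as1} bounds the dimension of this fibre at $x$ by $a-1$. This contradiction proves the claim.

It follows that $\mathcal{D}$ is the symmetric domain $D$. By Borel's theorem $\psi:S_\Gamma\to\hS$ is algebraic, and it is quasi-finite because it is an immersion.

Spread $\psi$ out to a morphism $S_\Gamma\times T\to\hS$ over $\Qbar$, with $T$ irreducible. The members of this family are homotopic, so they have the same monodromy. An irreducible complex local system carries at most one VHS up to shift \cite[Proposition 1.13]{De87}. Hence all members are equal to $\psi$, and $\psi$ is defined over $\Qbar$. \qed

\begin{cor}\label{schwarz}
The morphism $\psi:S_\Gamma\to\hS$ is dominated.
\end{cor}

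\begin{proof}
The holomorphic map $\tilde\psi$ does not increase Kobayashi norms, and its first component is the identity.
\end{proof}

\subsection{The abelian scheme}\label{scheme}
From now on $\hS$ is any Shimura variety with a ball factor. By weak approximation, $\bG$ has a maximal torus which is compact at all real places. Hence $\bG$ splits over a CM field $E\supset K$, which we take Galois over $\Q$. Let $V=E^{n+1}$ be the standard representation of $\bG_E$, viewed as a rational representation of $\hG$. We have
\[
V\otimes_\Q\C=\bigoplus_{\tau:E\to\C}V_\tau,\qquad V_{\bar\tau}=\overline{V_\tau}\cong V_\tau^* .
\]
If $\tau$ lies above $\sigma$, then $V_\tau$ is the standard representation of $G_\sigma$ or its dual. If moreover $\sigma\in\Sigma$, a point $z\in D$ gives a decomposition $V_\tau=V_\tau^{1,0}\oplus V_\tau^{0,1}$, with $V_\tau^{1,0}$ varying holomorphically.

Let $\Phi$ be a choice of one element in each pair $\{\tau,\bar\tau\}$ lying above a place outside $\Sigma$. Declare $V_\tau$ to be of type $(1,0)$ if $\tau\in\Phi$, and of type $(0,1)$ if $\bar\tau\in\Phi$. This makes $V$ a weight one VHS on $\hS$, which we denote by $V_\Phi$. It is polarised by $\tr_{E/\Q}(e\langle\,,\rangle)$, where $\langle\,,\rangle$ is an invariant Hermitian form on $V$ and $e\in E$ is totally imaginary with suitable signs. Set
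\[
H=\bigoplus_\Phi V_\Phi,\qquad H_\C=\bigoplus_{\Phi,\tau}H_{\Phi,\tau},\qquad H_{\Phi,\tau}=V_\tau .
\]
It is important for Lemma \ref{structure} that the sum is over \emph{all} choices of $\Phi$.

Fix a lattice $H_\Z$ and shrink $\Delta$. We get a quasi-finite morphism of Shimura varieties from $\hS$ to a Siegel modular variety, hence a polarised abelian scheme $\mathcal{A}\to\hS$ over $\Qbar$ with cohomology $H$. Its Hodge bundle has an orthogonal decomposition
\[
\omega=\bigoplus_{\Phi,\tau}\omega_{\Phi,\tau},\qquad\omega_{\Phi,\tau}=H^{1,0}_{\Phi,\tau}.
\]
The decomposition is cut out by endomorphisms of $\mathcal{A}$, so it is defined over $\Qbar$. For $z\in D^\vee$ we write $F_z\subset H_\C$ for the corresponding Hodge filtration.

\section{Mumford--Tate groups and endomorphisms}\label{secmt}

\subsection{Three codimensions}\label{three}
Fix $z\in D$. Let $M$ be the Mumford--Tate group of $H_z$, and let $\fm\subset\hg$ be the Lie algebra of its derived group. Superscripts $-1,0,1$ denote the Hodge grading, with $\hg^{-1}$ mapping $H^{1,0}$ to $H^{0,1}$. Thus $T_zD=\hg^{-1}$ and $T_zD_z=\fm^{-1}$. By the minimality of $M$, no strict rational ideal of $\fm$ contains $\fm^{-1}$ and $\fm^1$.

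A \emph{submodule} is an $M$-stable complex subspace of $H_\C$. It is compatible with the Hodge decomposition, and we call it \emph{pure} if it lies in $H^{1,0}$ or in $H^{0,1}$. The group $M$ lies in the product of $\hG$ and a torus acting by scalars on each $H_{\Phi,\tau}$. So the submodules of $V_\tau$ do not depend on $\Phi$. An automorphism $\gamma$ of $\C$ carries them to the submodules of $V_{\gamma\tau}$.

Let $P_z$ be the largest submodule contained in $H^{1,0}$. Define
\begin{align*}
k(z)&=\codim\{\xi\in\hg^{-1}:\xi P_z=0\},\\
c(z)&=\codim\{\xi\in\hg^{-1}:\xi\text{ commutes with }\End(H_z)\},
\end{align*}
where $\End(H_z)$ is the algebra of Hodge endomorphisms. If $\xi$ commutes with a projector onto $P_z$, then $\xi P_z\subset P_z\cap H^{0,1}=0$. Therefore
\begin{equation}\label{kc}
k(z)\leq c(z)\leq\codim D_z .
\end{equation}

For $\sigma\in\Sigma$ choose $\tau$ above $\sigma$, and let $(p_\sigma,q_\sigma)$ be the Hodge numbers of $V_\tau$. Let $i_\sigma$ and $j_\sigma$ be the dimensions of $P_z\cap H_{\Phi,\tau}$ and $P_z\cap H_{\Phi,\bar\tau}$. These are the dimensions of the largest submodules of $V_\tau$ of type $(1,0)$ and $(0,1)$ respectively. The other summands above $\sigma$ are isomorphic to these two as representations of $\hG$, and impose the same conditions on $\xi$. Hence
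\begin{equation}\label{kformula}
k(z)=\sum_{\sigma\in\Sigma}k_\sigma,\qquad k_\sigma=p_\sigma q_\sigma-(p_\sigma-i_\sigma)(q_\sigma-j_\sigma)\geq\max(i_\sigma,j_\sigma).
\end{equation}

Fix $\tau_1$ above $\sigma_1$ such that $\ell=V_{\tau_1}^{0,1}$ is a line. Exactly one irreducible summand of $V_{\tau_1}$ is not contained in $V_{\tau_1}^{1,0}$. Thus there is a decomposition into submodules
\[
V_{\tau_1}=V^+\oplus V^-,\qquad V^+=\ell\oplus\fm^1\ell,\qquad V^-\subset V^{1,0}_{\tau_1},
\]
with $V^+$ irreducible. Put $\dim V^+=m+1$, so that $k_{\sigma_1}=n-m$.

The space $\fm^1$ surjects onto $\Hom(\ell,\fm^1\ell)$, and by adjunction $\fm^{-1}$ surjects onto $\Hom(\fm^1\ell,\ell)$. Both kill $V^-$. So their projections to $\fg_{\sigma_1}$ generate
\[
\fs=\mathfrak{sl}(V^+)\subset\fg_{\sigma_1},
\]
and $D_z$ projects onto a linear subball $\B^m\subset\B^n$. If $r=1$, then $D_z=\B^m$ and the three numbers in \eqref{kc} are equal.

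\subsection{Large Mumford--Tate groups}
When $k(z)\leq n$, the domain $D_z$ is cut out by endomorphisms.

\begin{lemma}\label{structure}
Assume that $r\geq2$ and $k(z)\leq n$. Assume also that \textup{(a)} holds or that $m\geq n-1$. Then:
\begin{enumerate}
\item $\fm$ is $\Q$-simple and $k(z)\geq r(n-m)$.
\item $c(z)=\codim D_z$.
\item If $k(z)<c(z)$, then $\dim D_z\leq\frac12\dim D$. Moreover there are $\Phi,\Phi'$, an embedding $\tau$ above a place of $\Sigma\setminus\{\sigma_1\}$, and $u\in\End(H_z)_\C$ mapping $\overline{V^+}\subset H_{\Phi,\bar\tau_1}$ injectively into $H_{\Phi',\tau}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: the subalgebra $\fs$ is defined over $K$.} Let $\gamma\in\Aut(\C)$ be such that $\sigma=\gamma\sigma_1$ lies in $\Sigma\setminus\{\sigma_1\}$. In the decomposition $V_{\gamma\tau_1}=\gamma V^+\oplus\gamma V^-$ one summand is pure. Indeed either $V_{\gamma\tau_1}$ has a Hodge number equal to one, or $\dim V^-\leq1$. If $\gamma V^+$ were pure, \eqref{kformula} would give
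\[
k(z)\geq(n-m)+(m+1)>n .
\]
So $\gamma V^-$ is pure and $\gamma V^+$ is not. In particular $m\geq1$ and $k(z)\geq r(n-m)$.

The algebra $\fm_\C$ surjects onto $\mathfrak{sl}(\gamma V^+)$, compatibly with the gradings, and $\fm^{\pm1}$ kills $\gamma V^-$. Hence $\gamma\fs$ is generated by the projections of $\fm^{\pm1}$ to $\fg_\sigma$, and so depends only on $\sigma$. It follows that $\fs$ is stable under the automorphisms fixing $\sigma_1$. We may thus define $\fs_{\gamma\sigma_1}=\gamma\fs$ for every $\gamma$, and
\[
\hs=\bigoplus_\sigma\fs_\sigma
\]
is defined over $\Q$. Notice that $\fs_\sigma^{-1}\neq0$ if and only if $\sigma\in\Sigma$. The space $\hs^{-1}$ kills $P_z$, and by \eqref{kformula} it is the whole annihilator of $P_z$ in $\hg^{-1}$.

\emph{Step 2: the shape of $\fm$.} The algebra $\hs$ is normalised by $M$ and contains $\fm^{\pm1}$. Its intersection with $\fm$ is a rational ideal containing $\fm^{\pm1}$, so $\fm_\C\subset\hs$. Each projection $\fm_\C\to\fs_\sigma$ is onto. Write $\sigma\sim\sigma'$ if the two projections have the same kernel. Then $\fm_\C$ has one simple ideal for each equivalence class, embedded diagonally in the sum of the corresponding $\fs_\sigma$.

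The group $\Aut(\C)$ permutes the classes transitively. So they all have the same cardinality $e$, and $\fm$ is $\Q$-simple. This proves (1). The projections respect the gradings, so $\Sigma$ is a union of classes and
\begin{equation}\label{dime}
e\dim\fm^{-1}=\dim\hs^{-1}=\dim D-k(z).
\end{equation}

\emph{Step 3: the diagonals come from endomorphisms.} For $\tau$ above $\sigma$, put $V_\tau^+=\fs_\sigma V_\tau$, and let $V^-_\tau$ be the subspace killed by $\fs_\sigma$. Let $\sigma\sim\sigma'$ be in $\Sigma$. There is $\tau'$ above $\sigma'$ and an isomorphism of $\fm$-modules
\[
u:V_\tau^+\to V_{\tau'}^+ .
\]
Indeed, for any $\tau'$ the target is isomorphic to $V_\tau^+$ or to its dual, and we may replace $\tau'$ by $\bar\tau'$.

As $E$ is Galois, $\gamma\tau\mapsto\gamma\tau'$ is a well defined permutation of the embeddings of $E$. It commutes with complex conjugation. It preserves the set of embeddings above $\Sigma$, because $\gamma\sigma\sim\gamma\sigma'$. Take any $\Phi$, and let $\Phi'$ be its image under this permutation. View $u$ as a map $H_{\Phi,\tau}\to H_{\Phi',\tau'}$ killing $V_\tau^-$, and extend it by zero to $H_\C$.

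Every conjugate $\gamma u$ preserves the Hodge decomposition. If $\gamma\sigma\notin\Sigma$, its source and target are pure of the same type, by the choice of $\Phi'$. If $\gamma\sigma\in\Sigma$, the Hodge components of $V^+_{\gamma\tau}$ and of $V^+_{\gamma\tau'}$ are the images of $\fm^1$ and $\fm^{-1}$, and $\gamma u$ commutes with $\fm$. The span of the conjugates of $u$ is defined over $\Q$, so $u\in\End(H_z)_\C$.

If $\xi\in\hg^{-1}$ commutes with $\End(H_z)$, it kills $P_z$ and so lies in $\hs^{-1}$. Since it commutes with all the maps $u$, it lies in $\fm^{-1}$. This proves (2). If $k(z)<c(z)$, then $e\geq2$ by \eqref{dime}. This gives the inequality in (3). For the rest of (3), apply the construction of $u$ to the embedding $\bar\tau_1$ and a second place in the class of $\sigma_1$.
\end{proof}

\subsection{Two kinds of atypical points}

\begin{prop}\label{dichotomy}
Let $1\leq w\leq n$, and assume that \textup{(a)} holds or that $w\leq2$. If $\codim D_z>w$, then $c(z)>w$, and one of the following holds.
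\begin{itemize}
\item[(I)] $k(z)\geq w$.
\item[(II)] There are $\Phi,\Phi'$ and $\tau$, with $\tau$ above a place of $\Sigma\setminus\{\sigma_1\}$, such that $\omega_{\Phi',\tau}$ has rank one and some element of $\End(H_z)$ has a non-zero component $\omega_{\Phi,\bar\tau_1}\to\omega_{\Phi',\tau}$ at $z$.
\end{itemize}
\end{prop}

\begin{proof}
If $r=1$, or if $k(z)>n$, then $c(z)\geq k(z)>w$. So assume $r\geq2$ and $k(z)\leq n$.

Suppose first that Lemma \ref{structure} applies. Then $c(z)>w$. If (I) fails, then $k(z)<c(z)$, and the lemma provides $u$ and $\tau$. The space $\overline{V^+}$ has Hodge numbers $(1,m)$, and its $(1,0)$ part is $\omega_{\Phi,\bar\tau_1}$. To get (II) it remains to check that $\dim V^{1,0}_\tau=1$. This is clear if $m=n$. If $m<n$, then
\[
2\leq2(n-m)\leq k(z)<w\leq n .
\]
Thus $w\geq3$, so (a) holds, and $m>n/2$, so $m\geq2$. Hence $\dim V_\tau^{0,1}\geq2$, and (a) gives $\dim V_\tau^{1,0}=1$.

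If Lemma \ref{structure} does not apply, then $n-m\geq2\geq w$, and (I) holds. Commuting with $\End(H_z)$ imposes at least $n-m$ conditions on the $\sigma_1$-component of $\xi$. Let $\tau$ lie above another place $\sigma\in\Sigma$. Then $V_\tau$ is reducible, being conjugate to $V_{\tau_1}$. A non-trivial projector of $V_\tau$ which respects the Hodge decomposition does not commute with all of $\Hom(V_\tau^{1,0},V_\tau^{0,1})$. This imposes a condition on the $\sigma$-component of $\xi$, so $c(z)>n-m\geq w$.
\end{proof}

We also need our hypotheses to pass to subvarieties.

\begin{lemma}\label{inherit}
Let $W\to\hS$ be dominated, quasi-finite and defined over $\Qbar$. Let $W'\subset W$ be a subvariety of positive dimension defined over $\Qbar$, and let $z\in D$ lift a point which is Hodge generic in $W'$.
\begin{enumerate}
\item If $\fm$ is $\Q$-simple, a finite cover of $W'$ has a dominated quasi-finite morphism over $\Qbar$, with Hodge generic image, to a Shimura variety with a ball factor uniformised by $D_z$. If $\hS$ satisfies \textup{(a)}, so does this variety.
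\item If \textup{(a)} or \textup{(b)} holds and $\codim D_z<\dim W$, then $\fm$ is $\Q$-simple.
\end{enumerate}
\end{lemma}

\begin{proof}
Domination gives $m\geq1$.

(1) The simply connected cover of the derived group of $M$ is $\Res_{K'/\Q}\bG'$, with $K'$ totally real and $\bG'$ absolutely almost simple. One of its real factors is $\SU(1,m)$, and $D_z\to\B^m$ is the corresponding projection. The other factors are compact or Hermitian forms of $\SL_{m+1}$, hence special unitary groups.

A totally geodesic subdomain of a bounded symmetric domain is a linear section in the Harish-Chandra realisation, so its Kobayashi norm is the restriction of the ambient one. Applying this to $D_z\subset D$ and $\B^m\subset\B^n$ shows that domination is inherited. Under (a), each irreducible factor of $D_z$ embeds totally geodesically in a ball, and so is a ball.

(2) If $r=1$, then $D_z$ is irreducible, and each $\Q$-simple factor of $\fm$ contributes a factor to $D_z$. If $r\geq2$, we have $n-m\leq k(z)<\dim W\leq n$. Under (b) this gives $m\geq n-1$. So Lemma \ref{structure} applies in both cases.
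\end{proof}

\section{Heights of atypical points}\label{secheights}

\subsection{The pure part of an abelian variety}
Let $A$ and $N$ be as in Section \ref{facts}. For each character $\chi$ of the centre of $\End(A)_\Q$, let $H_\chi\subset H^1_{\mathrm{dR}}(A/\Qbar)$ be its eigenspace. Call $\chi$ \emph{pure} if $H_\chi\subset\omega_A$, and define
\[
Q_A=\omega_A\Big/\bigoplus_{\chi\text{ not pure}}(\omega_A\cap H_\chi).
\]
Over $\C$, the $H_\chi$ are the isotypic components for the Mumford--Tate group. So if $A$ is the fibre of $\mathcal{A}$ at $\pi(z)$, then $P_z$ is the sum of the pure $H_\chi$, and it maps isomorphically onto $Q_A$.

\begin{prop}\label{pure}
For every $\epsilon>0$ we have $\adeg Q_A\leq CN^\epsilon$, where $C$ depends only on $g$, $\deg\lambda$ and $\epsilon$.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to an isotypic factor.} Work in the bases given by (A1). The centre of $\End(A)$ is cut out by linear equations with small coefficients, so it is spanned over $\Q$ by small elements. A combination of these with bounded coefficients gives a small central element $\alpha$ on which the characters take distinct values. These values are algebraic integers, and all their conjugates are small.

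Let $\chi_0$ be pure. Let $A'\subset A$ be the isotypic component to which it belongs, with the restricted polarisation, and let $\omega_{A',\chi_0}\subset\omega_{A'}$ be the eigenspace. Restriction to $A'$, followed by $\prod_{\chi\neq\chi_0}(\alpha-\chi(\alpha))$, is an integral map $\omega_A\to\omega_{A',\chi_0}$ of small norm. As $\chi_0$ varies, these maps identify $Q_A$ with the direct sum of their targets. By \eqref{slope}, it is enough to bound each $\adeg\omega_{A',\chi_0}$.

The lattice $H_1(A'(\C),\Z)$ is the kernel on $H_1(A(\C),\Z)$ of a polynomial in $\alpha$ with small integer coefficients. Hence it has a small basis, and the polarisation of $A'$ has small degree. Let $L=\Q(\alpha|_{A'})$ be the centre of $\End(A')_\Q$. It has small discriminant. Since $H_{\bar\chi_0}$ is of type $(0,1)$, we have $\bar\chi_0\neq\chi_0$, and $L$ is a CM field.

The variety $A'$ has potentially good reduction everywhere. Indeed, let $T$ be the torus in the Raynaud extension at a place of semistable reduction. Then $X_*(T)_\Q$ is an $L$-vector space, and $\Lie T$ embeds in $\Lie A'$. If $T$ were non-trivial, every character of $L$ would occur in $\Lie A'$. But $\bar\chi_0$ does not occur.

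\emph{Step 2: auxiliary CM abelian varieties.} Let $a=\dim_LH^1(A'(\C),\Q)$. For a character $\chi$ of $L$, let $n_\chi=\dim H_\chi^{1,0}$, so that $n_\chi+n_{\bar\chi}=a$. Choose CM types $\Psi_1,\dots,\Psi_a$ of $L$ such that each $\chi$ lies in exactly $n_\chi$ of them. Then $\chi_0$ lies in all of them. Put $B_j=\C^{\Psi_j}/\Oo_L$.

Polarise $B_j$ by $\tr_{L/\Q}(e_jx\bar y)$, where $e_j\in\Oo_L$ is totally imaginary with the signs prescribed by $\Psi_j$. Since $\Oo_L$ has a small basis, we can choose $e_j$ with small conjugates. Their inverses are then small too, because the norm of $e_j$ is a non-zero integer. So this polarisation has small degree, and $H^1(B_j(\C),\Z)$ has a small basis. By (A2) and (A3), the line $\omega_{B_j,\chi_0}$ satisfies
\begin{equation}\label{cmline}
\adeg\omega_{B_j,\chi_0}\leq CN^\epsilon .
\end{equation}

\emph{Step 3: comparison of determinants.} Let $\mathcal{T}$ be the space of alternating $\Q$-linear maps
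\[
t:H^1(A'(\C),\Q)^{\otimes a}\longrightarrow\bigotimes_{j=1}^aH^1(B_j(\C),\Q)
\]
such that $t\circ\alpha_i=\alpha_j\circ t$ for all $i,j$. Here $\alpha_i$ denotes $\alpha$ acting on the $i$th factor. Then
\[
\mathcal{T}_\C=\bigoplus_{\chi:L\to\C}\Hom\Big(\det H_\chi,\ \bigotimes_jH^1(B_j)_\chi\Big).
\]
In each summand, source and target are lines of Hodge type $(n_\chi,a-n_\chi)$. So every $t\in\mathcal{T}$ is a morphism of Hodge structures. The Galois group permutes the summands transitively, so a non-zero $t\in\mathcal{T}$ has a non-zero component in each of them.

In our small bases, $\mathcal{T}$ is defined by equations with small integer coefficients in a bounded number of unknowns. By Cramer's rule it contains a non-zero integral element $t$ of small Hodge norm. Apply (A4) to $A'\times\prod_jB_j$. As the Hodge filtration is saturated in the de Rham lattice, $t$ induces an isomorphism
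\[
\det\omega_{A',\chi_0}\longrightarrow\bigotimes_j\omega_{B_j,\chi_0}
\]
which is integral and of small norm at all embeddings. We conclude by \eqref{slope} and \eqref{cmline}.
\end{proof}

\subsection{A height inequality}
Let $B$ be a smooth irreducible variety over $\Qbar$, carrying a polarised abelian scheme $\mathcal{A}$ with Hodge bundle $\omega$. Let $\mathcal{M}$ be a tensor product of determinants of subbundles and quotient bundles of $\omega$, and of their inverses. It has a Hodge metric, and $\adeg\mathcal{M}_y$ is defined for every $y\in B(\Qbar)$.

\begin{lemma}\label{inequality}
Assume that the curvature form of $\mathcal{M}$ is semipositive on $B(\C)$, and that it does not vanish identically on any non-constant holomorphic disc. Then there are $c,C>0$ and a dense open $B^\circ\subset B$ such that
\[
\adeg\mathcal{M}_y\geq c\,h(\mathcal{A}_y)-C\qquad\text{for all }y\in B^\circ(\Qbar).
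\]
\end{lemma}

\begin{proof}
The curvature form is closed and of type $(1,1)$. On the open set where its rank is maximal, its kernel therefore defines a foliation by complex submanifolds. By assumption the leaves are points. So the form is positive definite somewhere.

We may replace $B$ by a generically finite cover of a dense open subset. By Gabber's lemma \cite[Section 1]{De85}, we can then find a projective model $\mathcal{B}$ over the ring of integers of a number field, on which $\mathcal{A}$ extends to a semi-abelian scheme. After a modification of $\mathcal{B}$, the subbundles involved in $\mathcal{M}$ extend to subbundles of its Hodge bundle. We may also assume that the generic fibre $\overline B$ is smooth, with normal crossing boundary. Thus $\mathcal{M}$ extends to $\mathcal{B}$. The pullback of the semi-abelian scheme to the closure of $y$ is the connected N\'eron model of $\mathcal{A}_y$, so $\adeg\mathcal{M}_y$ is the height of $y$ for this metrised line bundle.

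The Hodge metric has logarithmic singularities \cite[Chapter V.4]{FC}. That is, a local weight $\varphi$ of $\mathcal{M}$ satisfies $|\varphi|=O(\log(-\log|f|))$, where $f$ is a local equation of the boundary. For $\eta>0$, the function $\varphi+\eta\log|f|$ is bounded above, so it extends plurisubharmonically. Letting $\eta\to0$, we see that the curvature of $\mathcal{M}$ is a positive current on $\overline B$. Its absolutely continuous part has positive volume, so $\mathcal{M}$ is big \cite[Theorem 1.2]{Bo}.

Let $h_0\geq1$ be a Weil height for an ample line bundle on $\overline B$. By Kodaira's lemma, a Weil height for $\mathcal{M}$ is at least $c'h_0-C'$ on a dense open subset. By concavity of the logarithm, it differs from $\adeg\mathcal{M}_y$ by $O(1+\log h_0(y))$. The same comparison for $\det\omega$ gives $h(\mathcal{A}_y)=O(h_0(y))$. The lemma follows.
\end{proof}

\subsection{The height bound}\label{setting}
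Let $W$ be as in Theorem \ref{general}, of dimension $w>0$. Apply Lemma \ref{as2} to the closure of $\psi(W)$. After shrinking, we obtain a smooth dominated locally closed subvariety $W^\circ\subset\hS$, dense in $\psi(W)$, with the properties stated there. Fix a number field $F$ over which $W^\circ$ and the polarised abelian scheme $\mathcal{A}$ are defined.

An atypical point $s$ of $W^\circ$ is an isolated point of the intersection with a special subvariety, so it is algebraic. Write $d(s)=[F(s):\Q]$, $h(s)=h(\mathcal{A}_s)$ and $N(s)=2d(s)h(s)$.

\begin{prop}\label{heightbound}
If the atypical points are Zariski dense in $W^\circ$, there is a constant $C$ such that infinitely many of them satisfy $h(s)\leq Cd(s)$.
\end{prop}

\begin{proof}
It is enough to find infinitely many atypical points with $h(s)\ll N(s)^{1/2}$. By Proposition \ref{dichotomy}, a Zariski dense set $\Xi$ of atypical points satisfies (I), or a Zariski dense set satisfies (II).

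\emph{Points of the first kind.} Passing to a dense subset of $\Xi$, we may assume that the numbers $b_{\Phi,\tau}=\dim(P_z\cap H_{\Phi,\tau})$ are constant. Let $Y\to W^\circ$ be the fibre product of the Grassmann bundles of rank $b_{\Phi,\tau}$ quotients of $\omega_{\Phi,\tau}$. It carries a tautological quotient
\[
0\to\mathcal{K}\to\omega\to\mathcal{Q}\to0 .
\]
For $s\in\Xi$, the quotient $Q_{\mathcal{A}_s}$ defines a point $y_s\in Y(\Qbar)$. Let $B$ be the smooth locus of a component of the Zariski closure of the $y_s$ which dominates $W^\circ$. We check that Lemma \ref{inequality} applies to $\mathcal{M}=\det\mathcal{Q}$.

Let $\mathcal{P}\subset\omega$ be the orthogonal complement of $\mathcal{K}$. Let $\theta$ be the Higgs field of $H$, and $\beta$ the second fundamental form of $\mathcal{K}$ in $\omega$. Combine Griffiths' formula for the curvature of $\omega$ with the formula for the curvature of a quotient. Up to a positive constant, the curvature of $\mathcal{M}$ on a tangent vector $\xi$ is
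\[
\|\theta(\xi)|_{\mathcal{P}}\|^2+\|\beta(\xi)\|^2\geq0 .
\]

Suppose that it vanishes on a non-constant holomorphic disc in $B$. As $\beta=0$, the bundle $\mathcal{P}$ is parallel for the Chern connection of $\omega$. As $\theta|_{\mathcal{P}}=0$, it is parallel for the flat connection of $H$. After lifting to $D$, it is therefore a constant subspace $P=\bigoplus P_{\Phi,\tau}$ of $H_\C$. A point of $Y$ is determined by $\mathcal{P}$ and by its image in $W^\circ$, so the image of the disc in $W^\circ$ is not constant. Its lift lies in
\[
Z=\{z\in D^\vee:P\subset F_z\}.
\]
In the notation of \eqref{kformula}, for $z\in Z$ the space $F_z\cap H_{\Phi,\tau}$ contains a fixed subspace of dimension $i_\sigma$. It also lies in the annihilator of a fixed subspace of $V_{\bar\tau}\cong V_\tau^*$ of dimension $j_\sigma$. By \eqref{kformula} and (I), we get $\codim Z\geq w$. This contradicts Lemma \ref{as2}.

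So Lemma \ref{inequality} applies. For the infinitely many $s$ with $y_s\in B^\circ$, Proposition \ref{pure} gives
\[
c\,h(s)-C\leq\adeg Q_{\mathcal{A}_s}\ll N(s)^{1/2}.
\]

\emph{Points of the second kind.} We may assume that $\Phi,\Phi'$ and $\tau$ are the same for all $s\in\Xi$. Let $\sigma$ be the place below $\tau$, so that $D_\sigma\cong\B^n$. View $\mathcal{L}_1=\omega_{\Phi,\bar\tau_1}$ as a subbundle of $\omega$, and $\mathcal{L}_2=\omega_{\Phi',\tau}$ as a quotient. We take $B=W^\circ$ and $\mathcal{M}=\mathcal{L}_1\otimes\mathcal{L}_2^{-1}$. The $\mathcal{L}_i$ are the tautological line bundles of $D_{\sigma_1}$ and $D_\sigma$. Up to a positive constant, the curvature of $\mathcal{M}$ on $\xi$ is thus
\[
\|\xi_{\sigma_1}\|^2-\|\xi_\sigma\|^2,
\]
which is non-negative by domination.

Suppose that it vanishes on a non-constant holomorphic disc, which we may take immersed. By domination its projection to $D_{\sigma_1}$ is an immersion, and the projection to $D_\sigma$ induces the same metric. By Calabi's rigidity theorem \cite{Ca}, the two projections differ by a biholomorphism $D_{\sigma_1}\to D_\sigma$. This is a projective transformation, and its graph defines an algebraic subvariety of $D^\vee$ of codimension $n\geq w$. Again this contradicts Lemma \ref{as2}.

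So Lemma \ref{inequality} applies. For $s\in\Xi$, some element of the basis of $\End(\mathcal{A}_s)$ given by (A1) induces a non-zero map $\mathcal{L}_{1,s}\to\mathcal{L}_{2,s}$. This map is integral and has small norm. By \eqref{slope}, the infinitely many $s\in\Xi\cap B^\circ$ satisfy
\[
c\,h(s)-C\leq\adeg\mathcal{M}_s\ll\log N(s).\qedhere
\]
\end{proof}

\section{Finiteness of atypical subvarieties}\label{secfinite}

\subsection{Counting Galois conjugates}

\begin{thm}\label{nondense}
Under the assumptions of Theorem \ref{general}, the union of the atypical subvarieties of $W$ is not Zariski dense.
\end{thm}

\begin{proof}
We may assume $w>0$, and we keep the notation of Section \ref{setting}. Suppose that the union is dense. By Lemma \ref{as2}, the atypical points are then dense in $W^\circ$. Proposition \ref{heightbound} gives infinitely many of them with $h(s)\leq Cd(s)$. By the Northcott property of the Faltings height, $d(s)$ is unbounded among these.

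Fix such a point, and put $d=d(s)$. It has $d/[F:\Q]$ conjugates over $F$. They lie in $W^\circ$ and have the same height. They are atypical, since by \cite{De82} the dimension of $\fm^{-1}$ is invariant under conjugation of the abelian variety.

Let $\mathcal{F}\subset D$ be a semialgebraic fundamental set made of finitely many Siegel sets, such that $\pi|_{\mathcal{F}}$ is definable in $\R_{\mathrm{an},\exp}$ \cite{KUY}. Lift each conjugate to a point $z\in\mathcal{F}$. On a Siegel set, the Hodge norm at $z$ is uniformly equivalent to $v\mapsto|a^{-1}v|$. Here $|\cdot|$ is a fixed norm, and $a$ lies in a fixed $\Q$-split torus of $\hG$. Applying the lower bound of (A1) to integral eigenvectors of the torus, we see that the eigenvalues of $a$ are bounded by a power of $d$. As $\det a=1$, so are those of $a^{-1}$.

By (A1), the algebra $\End(H_z)$ is therefore spanned by a tuple $\phi\in\End(H_\Z)^\nu$, with $\nu=(\dim H)^2$, whose matrices in a fixed basis of $H_\Z$ have entries $O(d^{C'})$.

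For any $\phi\in\End(H_\C)^\nu$, set
\[
Z_\phi=\{z'\in D^\vee:\phi_i(F_{z'})\subset F_{z'}\text{ for all }i\}.
\]
Near $z$, the filtrations $F_{z'}$ are the graphs of the maps $\xi:H_z^{1,0}\to H_z^{0,1}$ with $\xi\in\hg^{-1}$. A Hodge endomorphism of $H_z$ preserves such a graph if and only if it commutes with $\xi$. For our pairs $(\phi,z)$, Proposition \ref{dichotomy} thus gives $\codim_zZ_\phi=c(z)>w$. So they belong to the definable set
\[
\mathcal{Z}=\big\{(\phi,z)\in\End(H_\R)^\nu\times\mathcal{F}:\ \pi(z)\in W^\circ,\ z\in Z_\phi,\ \codim_zZ_\phi>w\big\}.
\]

We have found $\gg d$ points of $\mathcal{Z}$ with distinct second coordinates, whose first coordinates are integral of height $O(d^{C'})$. For $d$ large, the semi-rational counting theorem of Habegger and Pila \cite[Corollary 7.2]{HP16} gives a continuous path $(\phi(t),z(t))$ in $\mathcal{Z}$, with $\phi(t)$ semialgebraic and $z(t)$ non-constant.

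Let $T$ be the Zariski closure of the image of $\phi(t)$ in $\End(H_\C)^\nu$. It has dimension at most one. Hence the constructible set
\[
\{(\phi,z)\in T\times D^\vee:z\in Z_\phi,\ \codim_zZ_\phi>w\}
\]
has dimension at most $\dim D-w$. The closure $Z$ of its projection to $D^\vee$ has codimension at least $w$. But $Z\cap\pi^{-1}(W^\circ)$ contains the non-constant path $z(t)$, in contradiction with Lemma \ref{as2}.
\end{proof}

\subsection{Proof of Theorems \ref{general} and \ref{main}}

\begin{proof}[Proof of Theorem \ref{general}]
Let $W'$ be an irreducible component of the Zariski closure of the union of the atypical subvarieties of $W$. It is enough to show that $W'$ is atypical, for then the finitely many $W'$ are the maximal atypical subvarieties.

A maximal atypical subvariety is a component of the preimage of a special subvariety, so it is defined over $\Qbar$. Hence so is $W'$. Moreover the subvarieties $Y\subset W'$ with $\delta(Y)<\delta(W)$ have dense union in $W'$.

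Suppose that $\delta(W')\geq\delta(W)$. Then all these $Y$ are atypical in $W'$, and in particular $\dim W'>0$. If $z$ lifts a point which is Hodge generic in $W'$, the inequality reads
\[
\codim D_z\leq\dim W-\dim W'<\dim W .
\]
By both parts of Lemma \ref{inherit}, a finite cover of $W'$ satisfies the assumptions of Theorem \ref{general}. This contradicts Theorem \ref{nondense}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\dim W>0$. By Proposition \ref{modular} and Corollary \ref{schwarz}, the morphism $\psi:S_\Gamma\to\hS$ is dominated, quasi-finite and defined over $\Qbar$. By Lemma \ref{inherit}(1), Theorem \ref{general} applies to a finite cover of $W$.
\end{proof}

\subsection{Some corollaries and examples}\label{examples}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $W\subset S_\Gamma$ have positive dimension, so that its generic algebra $\fm$ is non-zero. Each $\Q$-simple factor of $\fm$ has a non-zero projection to every $\fg_\sigma$, because $\Aut(\C)$ permutes the places transitively. Since $\mathfrak{sl}_3$ does not contain two commuting non-zero semisimple subalgebras, $\fm$ is $\Q$-simple. Theorem \ref{main} applies.
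\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
By Theorem \ref{main}, it is enough to show that every point of the Hodge locus is atypical. Suppose instead that $0<\codim D_z\leq n$. Then Lemma \ref{structure} applies, and $r(n-m)\leq n<r$ forces $m=n$. So all the $V_\tau$ are irreducible, and $k(z)=0<c(z)$. By part (3) of the lemma, $\codim D_z\geq rn/2$. This exceeds $n$, since $r\geq3$.
\end{proof}

The family \eqref{curves} has weights $\mu=\frac1{20}(6,6,9,9,10)$. These satisfy Mostow's half-integrality condition, so the monodromy group is a lattice in $\PU(1,2)$ \cite{DM,Mo}. It contains a complex reflection of order $20$, so its trace field is $\Q(\cos(\pi/10))$. The conjugate indexed by $j\in(\Z/20\Z)^\times/\pm1$ has signature $(b-1,4-b)$, where $b$ is the sum of the fractional parts of the $j\mu_i$ \cite{DM}. For $j=1,3,7,9$ we find $b=2,3,1,2$. Thus $r=3$, and Corollary \ref{cor2} gives the statement made in the introduction.

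Next we check (a) for the two non-arithmetic classes in $\PU(1,3)$. The Deligne--Mostow lattice has weights $\frac1{12}(3,3,3,3,5,7)$. Its non-trivial conjugate has weights $\frac1{12}(3,3,3,3,1,11)$, of sum $2$, and so has signature $(1,3)$. Deraux's lattice $\mathcal{C}(G_{29},3)$ \cite{Der} contains the finite reflection group $G_{25}$, which comes from a parabolic subgroup of type $A_3$. This group acts irreducibly on a hyperplane of $\C^4$, so every conjugate Hermitian form is definite on a hyperplane.

\begin{rmk}
Theorem \ref{general} allows $n=1$. By the Schwarz lemma it then applies to any Fuchsian lattice with a modular embedding defined over $\Qbar$, such as a triangle group \cite{CW} or a Veech group \cite{MV}. If $r\geq3$, the proof of Corollary \ref{cor2} shows that the curve has only finitely many points on strict special subvarieties of the ambient Hilbert or quaternionic modular variety.
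\end{rmk}

\end{document}
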